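\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage,enumitem}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\dic}{\vec{\chi}}
\newcommand{\bic}{\overleftrightarrow{\omega}}
\newcommand{\Blank}{\mathrm{Blank}}
\newcommand{\e}{\mathrm{e}}

\title{Local Search Beyond Sparse Neighborhoods:\\ Coloring Oriented Graphs with $o(\Delta)$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s and Neumann-Lara conjectured in 1979 that the vertices of every oriented graph of maximum degree $\Delta$ can be partitioned into $O(\Delta/\ln\Delta)$ acyclic sets. This is the directed counterpart of Johansson's theorem on triangle-free graphs, but it allows neighborhoods to be complete, and to our knowledge every bound proved so far is linear in $\Delta$. We prove that $O(\Delta\sqrt{\ln\ln\Delta/\ln\Delta})$ acyclic sets suffice. The bound holds for list coloring, it holds when each vertex has only one of its in-degree and out-degree bounded by $\Delta$, and it is achieved by a polynomial-time local search algorithm. More generally, $o(\Delta)$ colors suffice for all digraphs whose bicliques have size $\Delta^{o(1)}$. As consequences we obtain, for large degree, a conjecture of Harutyunyan and Mohar, and the directed version of Reed's conjecture for all digraphs whose biclique number is at most a small power of the degree.

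The main new idea is to certify acyclicity locally, by labels that can be refined at a controlled cost. The algorithm combines resampling steps with irreversible greedy steps, and we analyze it with the point-to-set convergence condition of Achlioptas, Iliopoulos and Sinclair.
\end{abstract}

\section{Introduction}

Graph coloring has long been the main test of the Lov\'asz Local Lemma (LLL) and of the local search algorithms that grew out of the work of Moser and Tardos~\cite{MT}. Greedy coloring uses $\Delta+1$ colors on a graph of maximum degree $\Delta$, and the basic question is which local restrictions bring this down to $o(\Delta)$. Johansson~\cite{JO} showed that $O(\Delta/\ln\Delta)$ colors suffice for triangle-free graphs, and Molloy~\cite{Molloy} obtained the leading constant $1+o(1)$ with a local search algorithm. Achlioptas, Iliopoulos and Sinclair~\cite{AIS} introduced a convergence condition based on point-to-set correlations, and used it to extend Molloy's algorithm to graphs whose neighborhoods span few edges.

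This paper concerns a problem of the same kind in which neighborhoods may be complete. An \emph{oriented graph} is a digraph with no cycle of length one or two. The \emph{dichromatic number} $\dic(D)$ of a digraph $D$, introduced by Neumann-Lara~\cite{NL}, is the least number of colors with which its vertices can be colored so that no directed cycle is monochromatic. Erd\H{o}s and Neumann-Lara conjectured that oriented graphs of maximum degree $\Delta$ satisfy $\dic(D)=O(\Delta/\ln\Delta)$; see~\cite{Erdos,HM,KPA}. Random tournaments show that this would be best possible~\cite{EM}.

Progress on the conjecture has concerned the constant in front of $\Delta$. Write $d^+(v)$ and $d^-(v)$ for the out-degree and in-degree of $v$, and let
\[
\widetilde\Delta(D)=\max_v\sqrt{d^+(v)\,d^-(v)},\qquad
\Delta_{\min}(D)=\max_v\min\{d^+(v),d^-(v)\}\le\widetilde\Delta(D).
\]
Greedy coloring gives $\dic\le\Delta_{\min}+1$. For oriented graphs with $\widetilde\Delta$ large, Harutyunyan and Mohar~\cite{HM} proved that $\dic\le(1-\e^{-13})\widetilde\Delta$. As an intermediate goal they conjectured that $\dic\le\lceil\widetilde\Delta/2\rceil+1$. Golowich~\cite{Golowich} lowered the constant, and Kawarabayashi and Picasarri-Arrieta~\cite{KPA} proved that $\dic\le\frac{\sqrt2}{2}\widetilde\Delta+2$. We know of no earlier sublinear bound, even for the weaker problem of finding one acyclic set much larger than $n/\Delta$ in an oriented graph on $n$ vertices.

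\paragraph{A sublinear bound.}
Our main result is the following.

\begin{theorem}[Informal Statement]\label{thm:informal}
Every oriented graph $D$ with $\Delta_{\min}(D)\le d$ satisfies
\[
\dic(D)=O\!\left(d\,\sqrt{\frac{\ln\ln d}{\ln d}}\right),
\]
and such a coloring can be found efficiently, even from lists.
\end{theorem}

Theorem~\ref{thm:informal} does not prove the Erd\H{o}s--Neumann-Lara conjecture. It exceeds the conjectured bound by a factor of order $\sqrt{\ln d\,\ln\ln d}$, and Remark~\ref{rem:barrier} explains where the loss occurs.

\paragraph{Applications.}
The theorem settles the conjecture of Harutyunyan and Mohar for large degree, with any positive constant in place of $1/2$. Its formal version allows cycles of length two. That version proves the directed analogue of Reed's conjecture, posed in~\cite{KPA}, when the degree is large and the biclique number is at most a small power of the degree. We also obtain acyclic sets of size $\Omega\big(\frac nd\sqrt{\ln d/\ln\ln d}\big)$ in oriented graphs of average degree $d$, for which Aharoni, Berger and Kfir~\cite{ABK} conjectured the order $\frac nd\ln d$.

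\subsection{Technical overview}

Molloy's algorithm repairs a vertex $v$ by recoloring its neighborhood. The hope is that each color will either miss the neighborhood with noticeable probability or appear on it many times. Only a few colors can appear many times, so $v$ is left with many free colors.

For digraphs there is a natural reason to expect the same alternative. Every set of $N$ vertices in an oriented graph contains an acyclic set of size $\log_2N$. So a color that is available to many neighbors of $v$ ought to be used on many of them. The difficulty is that acyclicity is not a local property. Two neighbors of $v$ may each be able to take a color, and yet close a long monochromatic cycle if both take it. The rest of the coloring can make \emph{all} pairs of neighbors incompatible in this way. We could make the constraints local by giving each vertex a real number that must increase along monochromatic arcs. But then the rest of the coloring can confine the neighbors of $v$ to tiny windows, arranged in the wrong order, and the same obstruction returns.

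\paragraph{Refinable labels.}
We instead give each colored vertex a node of an ordered tree, and require monochromatic arcs to go from left to right. If a node is available to a vertex, then so are its children. Hence vertices that share an available node can be placed on its children in any order we like. Each step down the tree is charged a large factor in the weight of the coloring, so only shallow nodes matter, and there are few of these. Consequently, if the options available to the neighbors of $v$ have large total weight, then many neighbors share a node. Among these we can use the acyclic sets of the digraph itself.

\paragraph{A hybrid algorithm.}
We do not know how to sample efficiently from the resulting distribution on a neighborhood, and we do not need to. When the options for a color have small total weight, we resample the color among small sets only. When they have large total weight, we greedily build a large acyclic set. The greedy step is irreversible, but it moves to states so heavy that it barely distorts the measure.

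The only flaws are uncolored vertices. Addressing one usually introduces no new flaw, and occasionally introduces up to $\Delta+1$. The point-to-set charges of~\cite{AIS} are designed to separate these two outcomes.

Finally, a short reduction replaces the maximum degree by $\Delta_{\min}$. It orders the vertices according to a weighted count of the walks that leave or enter them.

\subsection{Related work}

Our treatment of a single color adapts an argument for undirected graphs with no large clique. It originates with Shearer~\cite{Shearer} and was developed by Bansal, Gupta and Guruganesh~\cite{BGG} and by Bonamy, Kelly, Nelson and Postle~\cite{BKNP}. The last authors proved that graphs of large maximum degree $\Delta$ and clique number $\omega$ have list chromatic number $O(\Delta\sqrt{\ln\omega/\ln\Delta})$. Resampling a neighborhood one color at a time appears in the work of Molloy~\cite{Molloy} and of Davies, Kang, Pirot and Sereni~\cite{DKPS}. A recent preprint~\cite{OpenAI} proves the bound $O_r(\Delta/\ln\Delta)$ for $K_r$-free graphs with $r$ fixed. Applied to the underlying graph of a digraph, these results give nothing when that graph has cliques of linear size, as it does for tournaments.

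\section{Statement of results}\label{sec:results}

\subsection{Coloring digraphs}

Digraphs are finite and have no loops or parallel arcs. A \emph{digon} is a pair of opposite arcs. A \emph{biclique} is a set of vertices any two of which are joined by a digon, and $\bic(D)$ is the size of a largest biclique. Thus $D$ is an oriented graph exactly when $\bic(D)\le1$. A set of vertices is \emph{acyclic} if it contains no directed cycle. Given a list $\mathcal L_v$ of colors for each vertex $v$, an \emph{$\mathcal L$-dicoloring} gives each vertex a color from its list so that every color class is acyclic.

\begin{theorem}[Main Result]\label{thm:main}
There is an absolute constant $C$ for which the following holds. Let $d\ge2$ and $\omega\ge1$ be integers, and let $D$ be a digraph with $\Delta_{\min}(D)\le d$ and $\bic(D)\le\omega$. If every list has size at least
\[
C\,d\,\sqrt{\frac{\ln(2\omega\ln d)}{\ln d}},
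\]
then $D$ has an $\mathcal L$-dicoloring. Given $D$, $d$, $\omega$ and the lists, a randomized algorithm finds one in expected polynomial time.
\end{theorem}

Let $N_v$ be the set of vertices joined to $v$ by an arc in at least one direction; we call them the \emph{neighbors} of $v$. The core of the proof is the following version for bounded degree, proved in Section~\ref{sec:algorithm}. In Section~\ref{sec:reduction} we derive Theorem~\ref{thm:main} from it.

\begin{theorem}\label{thm:bounded}
Let $\Delta\ge3$ and $\omega\ge1$ be integers. Let $D$ be a digraph on $n$ vertices with $\bic(D)\le\omega$ and $|N_v|\le\Delta$ for every $v$. If every list has size at least
\[
300\,\Delta\,\sqrt{\frac{\ln(8\omega\ln\Delta)}{\ln\Delta}},
\]
then an $\mathcal L$-dicoloring exists and can be found in expected time polynomial in $n$ and $\Delta$.
\end{theorem}

We have not tried to optimize the constants.

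\subsection{Applications}

Kawarabayashi and Picasarri-Arrieta~\cite{KPA} conjectured that every digraph satisfies
\begin{equation}\label{eq:reed}
\dic(D)\le\left\lceil\tfrac12\big(\widetilde\Delta(D)+1+\bic(D)\big)\right\rceil .
\end{equation}
This contains both Reed's conjecture and the conjecture of Harutyunyan and Mohar. We prove the following consequences of Theorem~\ref{thm:main} in Section~\ref{sec:applications}.

\begin{corollary}\label{cor:apps}
There are constants $c>0$ and $d_0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\widetilde\Delta(D)\ge d_0$ and $\bic(D)\le\widetilde\Delta(D)^c$, then $\dic(D)\le\widetilde\Delta(D)/2$. In particular, \eqref{eq:reed} holds for these digraphs, which include all oriented graphs with $\widetilde\Delta\ge d_0$.
\item If $d\ge d_0$, then every oriented graph with $n$ vertices and at most $dn$ arcs has an acyclic set of size at least $c\,\frac nd\sqrt{\ln d/\ln\ln d}$.
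\item An undirected graph of maximum degree $\Delta\ge2$ and clique number at most $\omega$ can be properly colored from any lists of size at least $c^{-1}\Delta\sqrt{\ln(2\omega\ln\Delta)/\ln\Delta}$, in expected polynomial time.
\end{enumerate}
\end{corollary}

In part (c) the existence of the coloring was already known~\cite{BKNP}. Our contribution there is an algorithm whose running time is polynomial in $\Delta$ for every $\omega$.

\subsection{The convergence condition}

Apart from Tur\'an's theorem, the only outside result we use is the following one from~\cite{AIS}.

Let $\Omega$ be a finite set of \emph{states}, let $\mu$ be a positive probability measure on $\Omega$, and let $f_1,\dots,f_n\subseteq\Omega$ be \emph{flaws}. Consider an algorithm that, in a state $\sigma$ lying in some flaw, takes the least $i$ with $\sigma\in f_i$ and moves to a state $\tau$ with probability $\rho_i(\sigma,\tau)$. The move \emph{introduces} $f_j$ if $\tau\in f_j$ and either $\sigma\notin f_j$ or $j=i$. For $S\subseteq[n]$, let $\mathrm{In}_i^S(\tau)$ be the set of $\sigma\in f_i$ for which the move $\sigma\to\tau$ introduces every flaw indexed by $S$. The \emph{charge} of $(i,S)$ is
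\[
\gamma_i^S=\max_{\tau\in\Omega}\ \frac1{\mu(\tau)}\sum_{\sigma\in\mathrm{In}_i^S(\tau)}\mu(\sigma)\rho_i(\sigma,\tau).
\]

\begin{theorem}[{\cite[Theorems 1.2 and 2.4]{AIS}}]\label{thm:AIS}
Let $\psi\in(0,1]$, and suppose that for every $i$,
\[
\frac1\psi\sum_{S\subseteq[n]}\gamma_i^S\,\psi^{|S|}\le\frac12 .
\]
Let $T_0=\log_2\big(1/\min_\sigma\mu(\sigma)\big)+n\log_2(1+1/\psi)$. Then, from any initial state and for any $s>0$, the algorithm reaches a state lying in no flaw within $2(T_0+s)$ steps with probability at least $1-2^{-s}$.
\end{theorem}

This is the case of their theorem in which all flaws have the same parameter $\psi$. Their formal statement uses charges that are at most the ones defined here.

\section{Coloring digraphs of bounded degree}\label{sec:algorithm}

In this section we prove Theorem~\ref{thm:bounded}. Put $L=\ln\Delta$ and $R=\ln(8\omega L)$. If $\sqrt{L/R}<11$, then every list has more than $\Delta$ colors and greedy coloring succeeds. We therefore assume that $\sqrt{L/R}\ge11$. Since $R\ge\ln 8$, this gives $L\ge250$. Define
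\begin{gather*}
g=\left\lfloor\tfrac1{11}\sqrt{L/R}\right\rfloor,\qquad m=4g,\qquad h=10g,\qquad
\theta=\frac1{m\lceil\Delta^{1/h}\rceil},\\
K=\frac{2m^h(8\omega)^m}{\theta},\qquad \delta=K^{-2g},\qquad
k=\left\lceil\frac{12\Delta}{g}\right\rceil,\qquad \ell=\frac{\delta k}{8}.
\end{gather*}
As $g\ge\frac1{22}\sqrt{L/R}$, we have $k\le300\Delta\sqrt{R/L}$. After discarding colors, we may assume that every list has exactly $k$ of them.

\begin{lemma}\label{lem:params}
We have $\Delta(m\theta)^h\le1$, $\ \Delta^{-2/5}\le\delta\le1/4$, and $\ell\ge\Delta^{11/20}$.
\end{lemma}

\begin{proof}
The first inequality follows from the definition of $\theta$, and $\delta\le1/4$ because $K\ge2$. Since $4\le m\le L$ and $\lceil\Delta^{1/h}\rceil\le2\Delta^{1/h}$,
\[
\ln K\le\ln4+(h+1)\ln m+m\ln(8\omega)+\frac Lh\le12gR+\frac{L}{10g}.
\]
Hence $2g\ln K\le24g^2R+L/5\le2L/5$, which is the lower bound on $\delta$. Finally, $\ell\ge\Delta^{3/5}/g\ge\Delta^{3/5}/L\ge\Delta^{11/20}$, since $L\ge250$.
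\end{proof}

\subsection{Labels}

A \emph{label} is a word of length at most $h$ over the alphabet $\{1,\dots,m\}$. The empty word is allowed. We write $|I|$ for the length of $I$, and $Ia$ for $I$ followed by the letter $a$. We write $I\prec J$ if neither word is a prefix of the other and $I$ has the smaller letter at the first position where they differ. We use three immediate properties of this relation.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} It has no cycles, since it is contained in the lexicographic order.
\item\label{L2} If $I\prec J$, then $I'\prec J'$ whenever $I$ is a prefix of $I'$ and $J$ is a prefix of $J'$.
\item\label{L3} If $|I|<h$ and $a<b$, then $Ia\prec Ib$.
\end{enumerate}

\begin{definition}
A \emph{state} $\sigma$ assigns to each vertex $v$ either $\Blank$ or a pair $(c,I)$, where $c\in\mathcal L_v$ and $I$ is a label. We require that $I\prec J$ whenever $u\to v$ is an arc with $\sigma(u)=(c,I)$ and $\sigma(v)=(c,J)$. The \emph{weight} $w(\sigma)$ is the product of $\theta^{|I|}$ over the labels $I$ of all non-blank vertices.
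\end{definition}

Let $\Omega$ be the set of states, and let $\mu$ be the probability measure proportional to $w$. By~\ref{L1}, every color class of a state is acyclic. So a state with no blank vertex gives an $\mathcal L$-dicoloring.

\subsection{The algorithm}

\subsubsection{The flaws}

For each vertex $v$ there is one flaw, $f_v=\{\sigma\in\Omega:\sigma(v)=\Blank\}$. The algorithm starts with every vertex blank. At each step it addresses the first blank vertex in a fixed ordering.

\subsubsection{The actions}

Call a color $c\in\mathcal L_v$ \emph{free for $v$} if no neighbor of $v$ has color $c$. Let $B_v$ be the set of states in which $v$ is blank and has fewer than $\ell$ free colors. To address $f_v$ in a state $\sigma$, the algorithm does one of two things.
\begin{itemize}
\item If $\sigma\notin B_v$, it gives $v$ a uniformly random free color, with the empty label.
\item If $\sigma\in B_v$, it runs the procedure {\sc Update}$(v,c)$ below once for each $c\in\mathcal L_v$, in a fixed order. We call this \emph{refreshing} $v$. The vertex $v$ itself stays blank.
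\end{itemize}

To describe {\sc Update}, fix $v$ and $c$. For a state $\sigma$, let
\[
T_c(\sigma)=\{(u,I): u\in N_v,\ \sigma(u)=(c,I)\},
\]
and let $\sigma^c$ be the state obtained by making these vertices blank. An \emph{option} is a pair $(u,I)$ such that $u\in N_v$ is blank in $\sigma^c$ and assigning $(c,I)$ to $u$ in $\sigma^c$ produces a state. Its weight is $\theta^{|I|}$. Let $W$ be the total weight of all options.

A set $T$ of options is \emph{feasible} if its vertices are distinct and making all of its assignments in $\sigma^c$ produces a state. Let $w(T)$ be the product of the weights of its members. The map $\tau\mapsto T_c(\tau)$ is a bijection from the states $\tau$ with $\tau^c=\sigma^c$ to the feasible sets, and
\begin{equation}\label{eq:factor}
w(\tau)=w(\sigma^c)\,w(T_c(\tau)).
\end{equation}
Call $T$ \emph{small} if $|T|<g$, and \emph{large} otherwise. Let $Z$ be the total weight of the small feasible sets. These include the empty set, so
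\begin{equation}\label{eq:Z}
1\le Z\le\sum_{j<g}\frac{W^j}{j!}\le\max\{W,2\}^g .
\end{equation}
The options, the feasible sets, $W$ and $Z$ all depend only on $\sigma^c$.

\medskip
\begin{algorithmic}[1]
\Procedure{Update}{$v,c$}
\If{$T_c(\sigma)$ is large}
\State Do nothing
\ElsIf{$W\le K^2$}
\State Replace $T_c(\sigma)$ by a small feasible set $T$, chosen with probability $w(T)/Z$\label{line:light}
\Else
\State Replace $T_c(\sigma)$ by the output of the procedure {\sc Grow}\label{line:heavy}
\EndIf
\EndProcedure
\end{algorithmic}
\medskip

The procedure {\sc Grow} is supplied by the next lemma. This is the only place where we use the bound on $\bic(D)$ and the ability to refine labels.

\begin{lemma}\label{lem:grow}
Suppose that $W>K^2$. There is a randomized procedure {\sc Grow}, depending only on $v$, $c$ and $\sigma^c$, that outputs a feasible set of size $m$ in expected polynomial time. The probability $p(T)$ that it outputs $T$ satisfies
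\[
p(T)\le W^{-2g}\,w(T).
\]
\end{lemma}

\begin{proof}
The options whose label has length $h$ have total weight at most $\Delta(m\theta)^h\le1$. There are fewer than $m^h$ shorter labels. Hence there is a label $I$ with $|I|<h$ for which the set $X=\{u:(u,I)\text{ is an option}\}$ satisfies
\begin{equation}\label{eq:block}
|X|\,\theta^{|I|}\ge\frac{W-1}{m^h}\ge\frac{W}{2m^h}.
\end{equation}
Take the lexicographically first such label. Since $W>K$ and $\theta\le1$, we have $|X|\ge(8\omega)^m$.

For $Y\subseteq X$ and $x\in Y$, let $Y(x)$ be the set of $y\in Y\setminus\{x\}$ such that $y\to x$ is not an arc. Call $x$ \emph{good in $Y$} if $|Y(x)|\ge|Y|/(8\omega)$. We claim that if $|Y|\ge2\omega$, then at least $|Y|/(8\omega)$ vertices are good in $Y$. By Tur\'an's theorem, at most $(1-1/\omega)|Y|^2/2$ pairs in $Y$ are digons. Every other pair contributes at least one to $\sum_x|Y(x)|$, so
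\[
\sum_{x\in Y}|Y(x)|\ge\frac{|Y|^2}{2\omega}-\frac{|Y|}2\ge\frac{|Y|^2}{4\omega}.
\]
The vertices that are not good contribute at most $|Y|^2/(8\omega)$ in total, and each good vertex contributes at most $|Y|$. The claim follows.

The procedure sets $Y_1=X$. For $i=1,\dots,m$, it chooses $x_i$ uniformly among the vertices that are good in $Y_i$, and sets $Y_{i+1}=Y_i(x_i)$. For $i\le m$ we have $|Y_i|\ge|X|/(8\omega)^{i-1}\ge8\omega$. So the claim applies at every step, and there are always at least $|X|/(8\omega)^m$ choices for $x_i$. The output is
\[
T=\{(x_1,I1),(x_2,I2),\dots,(x_m,Im)\}.
\]

By~\ref{L2}, each $(x_i,Ii)$ is an option. The vertices $x_i$ are distinct, and every arc $x_i\to x_j$ between them has $i<j$. So $T$ is feasible by~\ref{L3}. The set $T$ determines the sequence $x_1,\dots,x_m$, and $w(T)=\theta^{m(|I|+1)}$. By~\eqref{eq:block},
\[
\frac{p(T)}{w(T)}\le\left(\frac{(8\omega)^m}{|X|\,\theta^{|I|+1}}\right)^m\le\left(\frac KW\right)^m\le W^{-m/2}=W^{-2g}.
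\]
There are at most $2m^h\le K\le\Delta^{1/5}$ labels, so $I$ and $X$ can be found in polynomial time.
\end{proof}

\subsection{Proving termination}

\begin{lemma}\label{lem:charges}
For every vertex $v$ and every set $S$ of vertices:
\begin{enumerate}[label=(\alph*)]
\item if $S\not\subseteq N_v\cup\{v\}$, then $\gamma_v^S=0$;
\item if $S\ne\emptyset$, then $\gamma_v^S\le\e^{-\ell}$;
\item $\gamma_v^\emptyset\le1/\ell+\e^{-\ell}$.
\end{enumerate}
\end{lemma}

We first show how the lemma gives the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Take $\psi=4/\ell$. By Lemma~\ref{lem:params}, $\psi\le1$ and $\ell^2\ge\Delta^{11/10}\ge8(\Delta+1)$. Hence $(1+\psi)^{\Delta+1}\le\e^{4(\Delta+1)/\ell}\le\e^{\ell/2}$. By Lemma~\ref{lem:charges},
\[
\frac1\psi\sum_S\gamma_v^S\psi^{|S|}
\le\frac\ell4\left(\frac1\ell+\e^{-\ell}(1+\psi)^{\Delta+1}\right)
\le\frac14+\frac\ell4\,\e^{-\ell/2}\le\frac12 .
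\]
So Theorem~\ref{thm:AIS} applies, and the algorithm reaches a state with no blank vertex.

It remains to bound the running time. We have $\theta^{-h}\le(2m)^h\Delta\le\Delta^2$, so all weights $w(\sigma)$ lie in $[\Delta^{-2n},1]$. Also $|\Omega|\le(1+kK)^n$ and $\ell\le k\le12\Delta$. Thus $T_0=O(n\ln\Delta)$, and the expected number of steps is $O(n\ln\Delta)$.

Each step calls {\sc Update} at most $k$ times. The options can be listed in polynomial time, and their weights are rationals with $O(\ln\Delta)$ bits. Line~\ref{line:heavy} is covered by Lemma~\ref{lem:grow}.

We implement Line~\ref{line:light} by rejection sampling. Let $Q=\sum_{j<g}W^j/j!$, so that $Q\le K^{2g}=1/\delta$. Choose $j\in\{0,\dots,g-1\}$ with probability $W^j/(j!\,Q)$. Then draw $j$ options independently, each with probability proportional to its weight. Accept if they are distinct and form a feasible set, and otherwise repeat. One trial produces a given small feasible set $T$ with probability exactly $w(T)/Q$. So the accepted set has the required distribution, and the expected number of trials is $Q/Z\le1/\delta\le\Delta^{2/5}$.
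\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:charges}}

Fix $v$, and let $P_c$ be the transition matrix of {\sc Update}$(v,c)$ on $\Omega$. To a set $T$ of pairs we attach the discount
\[
\varphi(T)=\begin{cases}
1/2&\text{if }T=\emptyset,\\
1&\text{if }0<|T|<g,\\
1-2\delta&\text{if }|T|\ge g.
\end{cases}
\]
A state in $B_v$ receives little discount overall, because few of its colors are free and few can appear $g$ times on $N_v$. The next lemma says that, on the other hand, the flow into any state is discounted at every color.

\begin{lemma}\label{lem:onecolor}
For every $c\in\mathcal L_v$ and every state $\tau$,
\[
\sum_{\sigma\in\Omega}w(\sigma)\,\varphi(T_c(\sigma))\,P_c(\sigma,\tau)\le\left(1-\frac\delta2\right)w(\tau).
\]
\end{lemma}

\begin{proof}
Only states with $\sigma^c=\tau^c$ contribute. They all have the same feasible sets, the same $W$ and $Z$, and the same procedure {\sc Grow}. Let $T'=T_c(\tau)$, and let $\Lambda$ be the left-hand side divided by $w(\tau)$. By~\eqref{eq:factor},
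\[
\Lambda=\frac1{w(T')}\sum_{T\text{ feasible}}w(T)\,\varphi(T)\,\Pr[\text{{\sc Update} turns $T$ into $T'$}].
\]

Suppose first that $W\le K^2$. Then $Z\le1/\delta$ by~\eqref{eq:Z}. If $T'$ is large, only $T=T'$ contributes, and $\Lambda=1-2\delta$. If $T'$ is small, exactly the small sets contribute, and
\[
\Lambda=\frac1Z\sum_{T\text{ small}}w(T)\varphi(T)=1-\frac1{2Z}\le1-\frac\delta2 .
\]

Now suppose that $W>K^2$. The procedure then always ends with a large set, so $\Lambda=0$ if $T'$ is small. If $T'$ is large, the contributions come from $T=T'$ and from the small sets. By Lemma~\ref{lem:grow} and~\eqref{eq:Z},
\[
\Lambda\le1-2\delta+Z\,\frac{p(T')}{w(T')}\le1-2\delta+W^{-g}\le1-\delta. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:refresh}
For every state $\tau$, we have $\sum_{\sigma\in B_v}w(\sigma)\rho_v(\sigma,\tau)\le\e^{-\ell}\,w(\tau)$.
\end{lemma}

\begin{proof}
Let $c_1,\dots,c_k$ be the colors of $\mathcal L_v$ in the order in which they are updated. For $0\le i\le k$, define a row vector $x_i$, indexed by $\Omega$, by
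\[
x_i(\sigma)=w(\sigma)\prod_{j>i}\varphi(T_{c_j}(\sigma)).
\]
Updating $c_i$ does not change $T_{c_j}$ for any $j\ne i$. So Lemma~\ref{lem:onecolor} gives $x_{i-1}P_{c_i}\le(1-\delta/2)\,x_i$ in every coordinate. Since $x_k=w$ and the matrices are nonnegative,
\begin{equation}\label{eq:sweep}
x_0P_{c_1}\cdots P_{c_k}\le\e^{-\delta k/2}\,w=\e^{-4\ell}\,w .
\end{equation}

Let $\sigma\in B_v$. Fewer than $\ell$ of the sets $T_{c_j}(\sigma)$ are empty. These sets involve disjoint groups of neighbors of $v$, so at most $\Delta/g\le k/12$ of them are large. As $\delta\le1/4$, we have $1-2\delta\ge\e^{-3\delta}$. Therefore
\[
x_0(\sigma)\ge2^{-\ell}\,\e^{-\delta k/4}\,w(\sigma)\ge\e^{-3\ell}\,w(\sigma).
\]
For $\sigma\in B_v$ we have $\rho_v(\sigma,\tau)=(P_{c_1}\cdots P_{c_k})(\sigma,\tau)$. Combining the last inequality with~\eqref{eq:sweep} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:charges}]
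Addressing $f_v$ changes only vertices of $N_v\cup\{v\}$, which gives (a).

A move from a state of $f_v\setminus B_v$ colors $v$ and changes nothing else, so it introduces no flaw. For $S\neq\emptyset$, therefore, only states of $B_v$ contribute to $\gamma_v^S$, and Lemma~\ref{lem:refresh} gives (b).

For (c) we must add the contribution of $f_v\setminus B_v$. At most one such state $\sigma$ can move to a given $\tau$, namely $\tau$ with $v$ made blank. The move gives $v$ the empty label, so $w(\sigma)=w(\tau)$, and its probability is at most $1/\ell$.
\end{proof}

\begin{remark}\label{rem:barrier}
The square root has two sources. The analysis needs $K^{2g}$ to be a small power of $\Delta$. Finding an acyclic set of size $m=4g$ contributes the factor $(8\omega)^m$ to $K$, and a factor exponential in $m$ is unavoidable for random tournaments. Separately, the labels contribute $m^h\Delta^{1/h}$, which is $\exp(\Omega(\sqrt{\ln\Delta\,\ln m}))$ for every choice of $h$. A proof of the full conjecture along these lines would have to overcome both losses.
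\end{remark}

\section{Proof of main theorem}\label{sec:reduction}

A bound on $\Delta_{\min}$ allows vertices with arbitrarily many neighbors. We will rank the vertices so that all but a few arcs at each vertex go from a lower to a higher rank. Such arcs can then be ignored.

\begin{lemma}\label{lem:levels}
Let $H$ be a digraph in which every in-degree is at most $d$, where $d\ge1$. One can compute in polynomial time integers $a(v)\ge0$ with the following property: for every vertex $v$ and every integer $i\ge0$, at most $4d/2^i$ out-neighbors $u$ of $v$ have $a(u)\ge a(v)+i$.
\end{lemma}

\begin{proof}
Let $A$ be the adjacency matrix of $H$, with $A_{vu}=1$ when $v\to u$. Its column sums are at most $d$, so the series $y=\sum_{j\ge0}(2d)^{-j}A^j\mathbf 1$ converges. Its sum is the unique solution of the linear system $y=\mathbf 1+Ay/(2d)$. Hence $y(v)\ge1$ and
\[
\sum_{u:\,v\to u}y(u)\le2d\,y(v)
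\]
for every $v$. Put $a(v)=\lfloor\log_2y(v)\rfloor$. If $a(u)\ge a(v)+i$, then $y(u)>2^{i-1}y(v)$, and the bound follows.
\end{proof}

\begin{lemma}\label{lem:reduction}
Let $D$ be a digraph with $\Delta_{\min}(D)\le d$ and $\bic(D)\le\omega$, where $d\ge1$. One can compute in polynomial time a digraph $D'$ on the same vertex set such that:
\begin{enumerate}[label=(\alph*)]
\item every acyclic set of $D'$ is acyclic in $D$;
\item every vertex has at most $5d$ neighbors in $D'$;
\item $\bic(D')\le2\omega\log_2(8d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V^-$ be the set of vertices of in-degree at most $d$, and let $V^+$ be the set of the remaining vertices. Each vertex of $V^+$ has out-degree at most $d$. Apply Lemma~\ref{lem:levels} to $D[V^-]$ to obtain $a^-$, and to the reverse of $D[V^+]$ to obtain $a^+$. Define the \emph{rank}
\[
r(v)=\begin{cases}-1-a^-(v)&\text{if }v\in V^-,\\ a^+(v)&\text{if }v\in V^+.\end{cases}
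\]
Every vertex of $V^-$ has smaller rank than every vertex of $V^+$. We form $D'$ as follows. For each arc $u\to v$ of $D$, we put into $D'$ nothing if $r(u)<r(v)$, the arc $u\to v$ if $r(u)=r(v)$, and a digon between $u$ and $v$ if $r(u)>r(v)$.

For (a), let $U$ be acyclic in $D'$. It contains no digon of $D'$, so the rank never decreases along an arc of $D[U]$. A directed cycle of $D[U]$ would therefore have constant rank, and so it would be a cycle of $D'[U]$.

For (b), let $v\in V^-$. A neighbor $u$ of $v$ in $D'$ is either an in-neighbor of $v$ in $D$, or an out-neighbor with $r(u)\le r(v)$. There are at most $d$ of the first kind. Those of the second kind lie in $V^-$ and have $a^-(u)\ge a^-(v)$, so there are at most $4d$ of them. Similarly, a neighbor $u$ in $D'$ of a vertex $v\in V^+$ is either one of its at most $d$ out-neighbors in $D$, or one of its at most $4d$ in-neighbors in $V^+$ with $a^+(u)\ge a^+(v)$.

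For (c), let $U$ be a biclique of $D'$. The vertices of $U$ of any one rank form a biclique of $D$, so there are at most $\omega$ of them. Two vertices of $U$ of different ranks are joined in $D$ by an arc from the higher rank to the lower. If both lie in $V^-$, or both in $V^+$, then Lemma~\ref{lem:levels} shows that their ranks differ by at most $\log_2(4d)$. So each of $U\cap V^-$ and $U\cap V^+$ meets at most $\log_2(8d)$ ranks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:bounded} to the digraph $D'$ of Lemma~\ref{lem:reduction}, with $\Delta=5d$ and with $\omega'=\lfloor2\omega\log_2(8d)\rfloor$ in place of $\omega$. For $d\ge2$ we have $\ln(8\omega'\ln(5d))=O(\ln(2\omega\ln d))$, so the lists are large enough when $C$ is a sufficiently large absolute constant. By Lemma~\ref{lem:reduction}(a), an $\mathcal L$-dicoloring of $D'$ is also an $\mathcal L$-dicoloring of $D$. The lists have size $\Omega(d/\sqrt{\ln d})$, so a running time polynomial in $n$ and $d$ is polynomial in the size of the input.
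\end{proof}

Theorem~\ref{thm:informal} is the case $\omega=1$.

\section{Applications}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
Let $C$ be the constant of Theorem~\ref{thm:main}. We take $c$ sufficiently small in terms of $C$, and then $d_0$ sufficiently large.

For (a), put $d=\lfloor\widetilde\Delta(D)\rfloor\ge\Delta_{\min}(D)$ and $\omega=\bic(D)$. Then $\ln(2\omega\ln d)\le2c\ln d$. So Theorem~\ref{thm:main} gives $\dic(D)\le\lceil C\sqrt{2c}\,d\rceil\le\widetilde\Delta(D)/2$.

For (b), at least $n/2$ vertices have out-degree at most $2d$. By Theorem~\ref{thm:main}, the oriented graph they induce can be partitioned into $O(d\sqrt{\ln\ln d/\ln d})$ acyclic sets. Take the largest of these sets.

For (c), replace each edge by a digon. The resulting digraph has $\Delta_{\min}=\Delta$, its bicliques are the cliques of the graph, and its acyclic sets are the independent sets of the graph. Now apply Theorem~\ref{thm:main}.
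\end{proof}

\end{document}
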